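\documentclass{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Robust loss of smoothness in ideal MHD]{Robust loss of smoothness\\ in 3D ideal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a $C^1$-open set of magnetic fields between two plates from which no solution of the three-dimensional ideal MHD equations stays bounded in $C^{1,\alpha}$, whatever the initial velocity. This confirms, at the level of H\"older norms and for the full conservative dynamics, the spontaneous loss of smoothness predicted by Dungey and Parker. The fields have a spiral null point whose invariant manifolds reach both plates. The Lorentz force deforms the fluid at this point indefinitely, while hyperbolicity bounds the deformation in terms of the norm of the field. On $\TT^3$ we show that a generic solution in $H^s$, $s>\frac52$, blows up or is unbounded, and that the growth is exponential if the field has a hyperbolic closed line, as happens near chaotic ABC fields.
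\end{abstract}

\maketitle

\section{Introduction}

An ideal fluid preserves the topology of the fields that it transports, and this constraint is widely believed to make it lose smoothness as time goes by. The difficulty is to show that the loss is typical, and not a feature of specially prepared data. It is useful to recall first what is known for the Euler equations.

In two dimensions, Yudovich conjectured that the vorticity gradient grows without bound for a substantial set of data \cite{Yu,MSY}; see the survey \cite{DE}. Open sets of such data exist near certain stable steady states \cite{Na,DEJ}, and Alazard and Said \cite{AS} have recently shown that on $\TT^2$, where $\TT:=\RR/2\pi\ZZ$, they form a dense $G_\delta$ set in Sobolev spaces. In three dimensions there are now smooth solutions that blow up in finite time, see e.g.\ \cite{ABC}, but they arise from finely tuned data.

For a perfectly conducting fluid, the velocity $u$ and the magnetic field $B$ satisfy
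\begin{equation}\label{E.MHD}
\pd_tu+u\cdot\nabla u+\nabla P=B\cdot\nabla B\,,\qquad
\pd_tB+u\cdot\nabla B=B\cdot\nabla u\,,\qquad \Div u=\Div B=0\,.
\end{equation}
We write $\omega:=\curl u$ and $j:=\curl B$. Here the loss of smoothness is a central tenet of solar physics. Dungey \cite{Du} argued in 1953 that the field collapses at its zeros, or null points. Parker \cite{Pa} conjectured that a field whose lines are tied to two plates will, as a rule, develop singular currents by itself. The collapse of three-dimensional nulls is supported by linear analysis, model equations and simulations \cite{PNSP,KRT,FP}.

The rigorous evidence concerns equilibria. Cieliebak and Volkov \cite{CV} and Enciso and Peralta-Salas \cite{EP} found fields whose topology is not that of any smooth magnetohydrostatic equilibrium, the latter a locally generic set of them. Such results do not apply to \eqref{E.MHD}, which conserves energy: a solution need not approach an equilibrium, and the inertia of the fluid may balance the Lorentz force forever. For instance, on $\TT^3$ the pair $u=B$ is a steady solution for every $B$. Moreover, small localized perturbations of a uniform field in $\RR^3$ do remain smooth and bounded \cite{BSS}. To our knowledge, it was not known whether there is an open set of data for \eqref{E.MHD} all of whose solutions lose smoothness.

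We answer this question in Parker's geometry, the channel $M:=\TT^2\times[-1,1]$ bounded by two impermeable plates. The condition we need involves only the magnetic lines.

\begin{definition*}
An interior zero $p$ of $B$ is a \emph{spiral null} if $DB(p)$ has eigenvalues $-2\mu$ and $\mu\pm i\nu$, with $\mu\neq0$ and $\nu>0$. Its invariant manifolds of dimension one and two are the \emph{spine} and the \emph{fan}. The null is \emph{anchored} if the spine and the fan each contain a field line joining $p$ to the lower plate and one joining $p$ to the upper plate. These lines must stay in the interior of $M$ until they meet the plate transversally.
\end{definition*}

Fix $\alpha\in(0,1)$. By a \emph{classical solution} we mean a solution of \eqref{E.MHD} with $u,B$ of class $C^1$ in $(t,x)$, with $\nabla P$ continuous, with $B$ locally bounded in time in $C^{1,\alpha}(M)$, and with $u_3=0$ on the plates. We set
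\[
m(t):=1+\sup_{\tau\leq t}\|\omega(\tau)\|_{L^\infty}\,,\qquad
N(t):=2+\sup_{\tau\leq t}\|B(\tau)\|_{C^{1,\alpha}}\,.
\]

\begin{theorem}\label{T.main}
The smooth divergence-free fields on $M$ with an anchored null form a nonempty $C^1$-open set. If a classical solution exists for all $t\geq0$ and its initial magnetic field has an anchored null, then there is $c>0$ such that
\begin{equation}\label{E.main}
m(t)\,\log\big(m(t)N(t)\big)\geq ct\qquad\text{for all }t\geq0\,.
\end{equation}
\end{theorem}

Thus $m(t)+N(t)\geq ct/\log t$ for large $t$, and if the vorticity stays bounded then $N(t)$ grows exponentially. Nothing is assumed about the initial velocity or about further boundary conditions. One setting where the Cauchy problem is well posed is that of free-slip plates with normal magnetic field. There Theorem~\ref{T.main} gives an open set of smooth data whose solutions all leave every bounded subset of $C^{1,\alpha}$, in finite or infinite time (Remark~\ref{R.Cauchy}).

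Our use of robust hyperbolicity parallels that of Enciso, Kepplinger and Peralta-Salas \cite{EKP}. They obtained isolated steady Euler flows by choosing a field with hyperbolic dynamics, a property that survives $C^1$ perturbations and rules out the first integrals responsible for the flexibility of steady states. In the time-dependent problem an analogous flexibility takes the form of flows commuting with $B$, such as those generated by $B$ and by its first integrals. They deform the fluid without changing the field. At an anchored null, hyperbolicity and the plates remove this freedom robustly: the deformation of the fluid is controlled by a power of $\|B\|_{C^{1,\alpha}}$. On the other hand, the circulation around the null is strictly monotone, much like Yudovich's local Lyapunov function \cite{Yu}, and this forces the deformation to degenerate. The proof is given in Section~\ref{S.null}, except for the control of the deformation, which occupies Section~\ref{S.rigid}.

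Robust hyperbolicity is also effective without plates or nulls. Let $X^s$ be the space of pairs of divergence-free $H^s$ fields on $\TT^3$. Let $\lambda(B)$ be the supremum of the positive Lyapunov exponents of the hyperbolic closed lines of $B$, with $\lambda(B):=0$ if there are none. In Section~\ref{S.torus} we prove the analog of Yudovich's conjecture for \eqref{E.MHD}, with a rate:

\begin{theorem}\label{T.torus}
Let $s>\frac52$. For all $(u_0,B_0)$ in a dense $G_\delta$ subset of $X^s$, either the solution blows up in finite time, or it is unbounded in $H^s$ and
\[
\limsup_{t\to\infty}\frac1t\log\|(u,B)(t)\|_{H^s}\geq\frac{2s}3\,\lambda(B_0)\,.
\]
\end{theorem}

The function $\lambda$ is lower semicontinuous in $C^1$. It is positive at the chaotic ABC fields of \cite{Chi} used in \cite{EKP}, so the generic growth is exponential in a $C^1$-neighborhood of these equilibria.

Two limitations should be noted. We do not show that the singularity forms in finite time, nor that $j$ itself is unbounded. Also, Theorem~\ref{T.main} relies on a null, so it does not address Parker's conjecture on the equilibria of braided fields without zeros.

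\section{Anchored nulls: proof of Theorem~\ref{T.main}}\label{S.null}

Let $\Phi_t$ be the flow of $u$. It is a volume-preserving $C^1$ diffeomorphism of $M$ that preserves each plate, and the second equation in \eqref{E.MHD} gives
\begin{equation}\label{E.frozen}
B(t,\Phi_t(x))=D\Phi_t(x)\,B_0(x)\,.
\end{equation}
Let $p$ be a spiral null of $B_0$. Since \eqref{E.MHD} is invariant under $B\mapsto-B$, we may assume that $\mu>0$. Set
\[
p(t):=\Phi_t(p)\,,\qquad L(t):=D\Phi_t(p)\,,\qquad A(t):=DB(t,p(t))\,.
\]
By \eqref{E.frozen}, $p(t)$ is a zero of $B(t)$ and $A(t)L(t)=L(t)A(0)$, so the eigenvalues are conserved, as observed in \cite{KRT}. Choose a real basis $e,v_1,v_2$ adapted to $A(0)$, in such a way that the vectors $E:=Le$ and $V_i:=Lv_i$ satisfy, for all $t$,
\begin{equation}\label{E.basis}
AE=-2\mu E\,,\qquad AV_1=\mu V_1+\nu V_2\,,\qquad AV_2=-\nu V_1+\mu V_2\,.
\end{equation}
We will follow the stretching of the fan and the flux of vorticity through it,
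\[
R(t):=|V_1|^2+|V_2|^2\,,\qquad \Omega(t):=\omega(t,p(t))\cdot(V_1\times V_2)\,.
\]

For a matrix $S$, write $[S]:=SV_1\cdot V_2-SV_2\cdot V_1$. This is the scalar product of $V_1\times V_2$ with the curl of the linear field $y\mapsto Sy$. Hence $\Omega=[Du]$, and \eqref{E.basis} yields
\begin{equation}\label{E.j}
j(t,p(t))\cdot(V_1\times V_2)=[A]=\nu R\,,\qquad [A^2]=2\mu\nu R\,.
\end{equation}
The second identity expresses the known fact that the Lorentz force at a spiral null cannot be balanced by pressure \cite{PNSP}. It has the following dynamical consequence.

\begin{lemma}\label{L.Kelvin}
$\Omega'(t)=2\mu\nu R(t)$.
\end{lemma}

\begin{proof}
Let $\Gamma_\ep(t)$ be the image under $\Phi_t$ of the loop $\theta\mapsto p+\ep(v_1\cos\theta+v_2\sin\theta)$. Kelvin's computation, which is valid for $C^1$ solutions, gives
\begin{equation}\label{E.Kelvin}
\oint_{\Gamma_\ep(t)}u\cdot dl-\oint_{\Gamma_\ep(0)}u_0\cdot dl=\int_0^t\oint_{\Gamma_\ep(\tau)}(B\cdot\nabla B)\cdot dl\,d\tau\,.
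\end{equation}
The loop $\Gamma_\ep(t)$ equals $p(t)+\ep(V_1\cos\theta+V_2\sin\theta)$ up to an error that is $o(\ep)$ in $C^1$. So a continuous field of the form $Y_0+S(y-p(t))+o(|y-p(t)|)$ has circulation $\pi\ep^2[S]+o(\ep^2)$ along it. This applies to $u$ with $S=Du$. It also applies to $B\cdot\nabla B$ with $S=A^2$, because $B$ vanishes at $p(t)$. The errors are locally uniform in time. Divide \eqref{E.Kelvin} by $\pi\ep^2$, let $\ep\to0$ and use \eqref{E.j}.
\end{proof}

The other ingredient is purely kinematic, and is proved in Section~\ref{S.rigid}.

\begin{proposition}\label{P.rigid}
If $p$ is anchored, there is a constant $C$, depending only on $B_0$, $\alpha$ and the chosen basis, such that
\[
C^{-1}N(t)^{-8/\alpha}\leq R(t)\leq C\,N(t)^{3+4/\alpha}\,.
\]
\end{proposition}

\begin{proof}[Proof of \eqref{E.main}]
We have $|\Omega|\leq\frac12|\omega|R$, and $m$ is nondecreasing. So Lemma~\ref{L.Kelvin} implies
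\begin{equation}\label{E.ineq}
\Omega'(\tau)\geq\frac{4\mu\nu}{m(t)}\,|\Omega(\tau)|\qquad\text{for }0\leq\tau\leq t\,.
\end{equation}
Since $\Omega$ is strictly increasing, there are two cases.

Suppose first that $\Omega(t_0)>0$ for some $t_0$. For $t\geq t_0$, \eqref{E.ineq} and the upper bound for $R$ give
\[
\Omega(t_0)\,e^{4\mu\nu(t-t_0)/m(t)}\leq\Omega(t)\leq C\,m(t)N(t)^{3+4/\alpha}\,.
\]
Otherwise $\Omega<0$ at all times. For $t\geq1$, the lower bound for $R$, Lemma~\ref{L.Kelvin} and \eqref{E.ineq} give
\[
\frac{2\mu\nu}{C}\,N(t)^{-8/\alpha}\leq\Omega(t)-\Omega(t-1)\leq|\Omega(t-1)|\leq|\Omega(0)|\,e^{-4\mu\nu(t-1)/m(t)}\,.
\]
In both cases we obtain \eqref{E.main} for large $t$ by taking logarithms. On bounded time intervals it holds because $m\log(mN)\geq\log2$.
\end{proof}

The next lemma completes the proof of Theorem~\ref{T.main}.

\begin{lemma}\label{L.example}
Having an anchored null is a $C^1$-open condition. It is satisfied by a smooth divergence-free field which, near the plates, is vertical and independent of $x_3$.
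\end{lemma}

\begin{proof}
A hyperbolic zero, its eigenvalues and its local invariant manifolds depend continuously on the field in the $C^1$ topology. So do compact arcs of field lines and their transverse intersections with the plates. This proves openness.

Consider the divergence-free linear field
\[
Y:=(x_1-x_2,\;x_1+x_2,\;3x_1-x_2-2x_3)\,.
\]
The origin is a spiral null with $\mu=\nu=1$. Its spine is the vertical axis. Its fan is the plane $x_3=x_1$, which contains the lines $\pm e^\sigma(\cos\sigma,\sin\sigma,\cos\sigma)$, $\sigma\leq0$. These reach the two plates transversally at $\sigma=0$, and not before. All four anchoring lines lie in the column $x_1^2+x_2^2\leq1$. Cutting off a vector potential of $Y$ in the horizontal variables, we get a smooth divergence-free field $\widetilde Y$ on $M$ that equals $Y$ for $x_1^2+x_2^2\leq4$.

Now take a smooth function $\vartheta$ on $[-1,1]$ with $0\leq\vartheta'\leq1$, which is the identity on $[-1+\delta,1-\delta]$ and is constant near $\pm1$. The field
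\[
B_0(x):=\big(\vartheta'(x_3)\widetilde Y_1,\;\vartheta'(x_3)\widetilde Y_2,\;\widetilde Y_3\big)\,,\qquad\text{with $\widetilde Y$ evaluated at }(x_1,x_2,\vartheta(x_3))\,,
\]
is divergence-free and has the required form near the plates. It agrees with $\widetilde Y$ outside two layers of width $\delta$. Near the endpoints of the four lines, $B_0$ is bounded and its third component is bounded away from zero, uniformly in $\delta$. For small $\delta$ the lines therefore cross the layers and meet the plates transversally.
\end{proof}

\begin{remark}\label{R.Cauchy}
Free-slip plates with normal field are described by requiring that $u_1,u_2,B_3$ extend evenly, and $u_3,B_1,B_2$ oddly, across each plate. The extensions live on a flat torus, and \eqref{E.MHD} preserves these parities. The Cauchy problem in this class is therefore locally well posed in $H^s$, $s>\frac52$, and a solution persists, with any additional regularity it has, as long as its $C^1$ norm is bounded \cite{Ma,CKS}. The field of Lemma~\ref{L.example} belongs to this class. Hence the smooth data with an anchored null form a nonempty open set, and each of them either blows up in $C^1$ in finite time or satisfies \eqref{E.main}.

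Theorem~\ref{T.main} applies equally to classical solutions with fixed or driven footpoints, although we do not discuss their existence. It also shows that a field with an anchored null is not part of any steady or time-periodic classical solution.
\end{remark}

\begin{remark}
Lemma~\ref{L.Kelvin} does not use the plates, and it yields wandering solutions of \eqref{E.MHD} on $\TT^3$ (compare the question about the Euler equations in \cite{Kh}). By \eqref{E.j}, $\mu\Omega$ has the sign of $\mu(\omega\cdot n)(j\cdot n)$, where $n$ is normal to the fan. Once this quantity is positive at a spiral null, it stays positive. Take a smooth field whose zeros are nondegenerate, with simple eigenvalues, and include a spiral null. Release it from rest. For small $\ep>0$ the quantity is negative at every spiral null at time $-\ep$, and positive at time $\ep$. By continuous dependence, the state at time $-\ep$ has a neighborhood in $X^s$ to which no solution starting there returns after time $2\ep$.
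\end{remark}

\section{Chaotic fields: proof of Theorem~\ref{T.torus}}\label{S.torus}

In the Els\"asser variables $z^\pm:=u\pm B$, Equations \eqref{E.MHD} read
\[
\pd_tz^\pm+z^\mp\cdot\nabla z^\pm+\nabla P=0\,,\qquad \Div z^\pm=0\,.
\]
We norm $X^s$ with the $H^s$ norm of $z:=(z^+,z^-)$. Let $\varphi_t$ be the flow of $B_0$. By \eqref{E.frozen}, the flows of $z^\pm$ are $\Phi_t^\pm=\Phi_t\circ\varphi_{\pm t}$, so $\varphi_{2t}=(\Phi_t^-)^{-1}\circ\Phi_t^+$. A $3\times3$ matrix $S$ of determinant one satisfies $|S|\leq|S^{-1}|^2$. Therefore
\begin{equation}\label{E.Els}
\|D\varphi_{2t}\|_{L^\infty}\leq\max_\pm\|(D\Phi_t^\pm)^{-1}\|_{L^\infty}^3\,.
\end{equation}
Thus, however the fluid moves, one of the two flows inherits the stretching of the initial magnetic lines.

We turn this stretching into growth by launching an Alfv\'en wave packet. The mechanism is known at the linear level \cite{SS,FV}. The passage from Lagrangian stretching to generic growth follows the scheme used for the planar Euler equations in \cite{Ko,DE,AS}.

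\begin{lemma}\label{L.packet}
Let $z$ be a smooth solution on $[0,\tau]$ such that $B_0$ does not vanish on any open set. Suppose that all solutions with data at distance at most $\ep$ from $z(0)$ in $X^s$ exist on $[0,\tau]$ and have norm at most $\Lambda$ there. Then $\|(D\Phi_\tau^\pm)^{-1}\|_{L^\infty}^s\leq8\Lambda/\ep$.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider $\Phi^-$. Let $0<K<\|(D\Phi_\tau^-)^{-1}\|_{L^\infty}$. There are a unit vector $k$ and a small ball $U$ on which $k\cdot B_0\neq0$ and $|(D\Phi_\tau^-)^{-T}k|>K$. On $\Phi_t^-(U)$ define a phase by $\phi(t,\Phi_t^-(x))=k\cdot x$, and put $\xi:=\nabla\phi$. Then $|\xi(\tau)|>K$. Since $\varphi_t$ preserves $B_0$, formula \eqref{E.frozen} also holds for $\Phi_t^-$, so $B\cdot\xi$ is constant along this flow and does not vanish.

Take a real field $b(0)\in C_c^\infty(U)$, orthogonal to $k$ and of unit $L^2$ norm, and solve the linear equation
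\[
(\pd_t+z^-\cdot\nabla)b=\kappa\xi\,,\qquad \kappa:=\frac{\xi\cdot(b\cdot\nabla z^-)}{|\xi|^2}\,.
\]
Then $b\cdot\xi=0$ at all times, so $\|b(t)\|_{L^2}=1$. The field
\[
b^-:=\frac{\kappa\xi-b\cdot\nabla z^-}{2iB\cdot\xi}
\]
is orthogonal to $\xi$ too. For $f\perp\xi$, the divergence-free field
\[
\mathcal C_nf:=\curl\Big(\frac{ie^{in\phi}}{n|\xi|^2}\,\xi\times f\Big)
\]
has the form $e^{in\phi}(f+n^{-1}f_1)$, with $f_1$ smooth and independent of $n$. Define
\[
w^+:=\operatorname{Re}\mathcal C_nb\,,\qquad w^-:=n^{-1}\operatorname{Re}\mathcal C_nb^-\,,\qquad q:=n^{-1}\operatorname{Re}(i\kappa e^{in\phi})\,.
\]
We have $(\pd_t+z^-\cdot\nabla)\phi=0$ and $(\pd_t+z^+\cdot\nabla)\phi=2B\cdot\xi$. The terms of order one therefore cancel in both linearized equations, leaving
\begin{equation}\label{E.lin}
\pd_tw^\pm+z^\mp\cdot\nabla w^\pm+w^\mp\cdot\nabla z^\pm+\nabla q=O(n^{-1})\quad\text{in }L^2\,.
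\end{equation}
Recall the standard limit $n^{-r}\|e^{in\phi}f\|_{H^r}\to\||\xi|^rf\|_{L^2}$, valid for all real $r$ when $f$ is smooth and $\xi\neq0$ on its support. Together with the Riemann--Lebesgue lemma, it gives
\[
\|w(0)\|_{H^s}\leq(1+o(1))n^s\,,\qquad \|w^+(\tau)\|_{H^{-s}}\leq(1+o(1))(nK)^{-s}\,,\qquad \|w^+(\tau)\|_{L^2}^2\to\tfrac12\,.
\]

Let $z+\delta$ be the solution with datum $z(0)+\frac\ep2n^{-s}w(0)$. For large $n$ the hypothesis applies to it, so $\|\delta\|_{H^s}\leq2\Lambda$ on $[0,\tau]$. The difference $\delta$ solves the linearized equations with right-hand side $-\delta^\mp\cdot\nabla\delta^\pm$. This term does not contribute to the $L^2$ energy estimate, whence $\|\delta\|_{L^2}=O(n^{-s})$. As $s>\frac52$, interpolation gives $\|\nabla\delta\|_{L^\infty}\to0$. The right-hand side is thus $o(n^{-s})$ in $L^2$. Comparing with \eqref{E.lin} by another energy estimate, we find
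\[
\big\|\delta(\tau)-\tfrac\ep2n^{-s}w(\tau)\big\|_{L^2}=o(n^{-s})\,.
\]
Consequently,
\[
\big(\tfrac\ep4+o(1)\big)n^{-s}=\langle\delta^+(\tau),w^+(\tau)\rangle_{L^2}\leq2\Lambda(1+o(1))(nK)^{-s}\,,
\]
so $K^s\leq8\Lambda/\ep$.
\end{proof}

We can now prove the theorem. For a rational $\gamma\geq0$ and a positive integer $\ell$, let $F_{\gamma,\ell}$ be the set of data whose solution is global and satisfies $\|z(t)\|_{H^s}\leq\ell e^{\gamma t}$ for all $t\geq0$. This set is closed, by continuous dependence and the continuation criterion. Put $O_0:=X^s$ and, for $\gamma>0$,
\[
O_\gamma:=\Big\{(u_0,B_0):\lambda(B_0)>\frac{3\gamma}{2s}\Big\}\,.
\]
These sets are open, because hyperbolic closed lines persist under $C^1$ perturbations and their exponents vary continuously.

We claim that $F_{\gamma,\ell}\cap O_\gamma$ is nowhere dense. If not, it contains a closed ball of some radius $2\ep$. In the concentric ball of radius $\ep$, choose a smooth datum for which $B_0$ is a nonzero trigonometric polynomial. By Lemma~\ref{L.distortion} in the Appendix, we can also arrange that $\sup_{t\geq0}\|D\varphi_t\|_{L^\infty}=\infty$. Lemma~\ref{L.packet} and \eqref{E.Els} give
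\[
\|D\varphi_{2t}\|_{L^\infty}\leq\big(8\ell e^{\gamma t}/\ep\big)^{3/s}\qquad\text{for all }t\geq0\,.
\]
If $\gamma=0$, this contradicts the choice of $B_0$. If $\gamma>0$, it implies $2\lambda(B_0)\leq3\gamma/s$, contrary to the definition of $O_\gamma$.

By Baire's theorem, the complement of the union of the sets $F_{\gamma,\ell}\cap O_\gamma$ contains a dense $G_\delta$ set. A global solution with datum in this set satisfies $\sup_te^{-\gamma t}\|z(t)\|_{H^s}=\infty$ for $\gamma=0$ and for every positive rational $\gamma<\frac{2s}3\lambda(B_0)$. Theorem~\ref{T.torus} follows.

\section{Rigidity of the flow map at an anchored null}\label{S.rigid}

This section proves Proposition~\ref{P.rigid}. We fix $t$, omit it from the notation, and lift everything to the convex set $\RR^2\times[-1,1]$. We write $\Phi:=\Phi_t$ and $\bar p:=\Phi(p)$. The constants $c,C>0$ depend only on $B_0$, $\alpha$ and the basis $e,v_1,v_2$. In particular, they do not depend on $\Phi$.

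Let $F$ be the matrix with columns $E/|E|$, $V_1/\sqrt R$ and $V_2/\sqrt R$. Then $|F|\leq\sqrt2$, and by \eqref{E.basis} the symmetric part of $F^{-1}AF$ is $\diag(-2\mu,\mu,\mu)$. The first step is to show that this frame degenerates only if $N$ is large.

\begin{lemma}\label{L.frame}
$|\det F|\geq cN^{-3}$ and $|F^{-1}|\leq CN^3$.
\end{lemma}

\begin{proof}
The first identity in \eqref{E.j} gives $|V_1\times V_2|\geq cR/N$. The projection onto $\RR E$ along the plane spanned by $V_1$ and $V_2$ is
\[
\Pi=\frac{(A-\mu I)^2+\nu^2I}{9\mu^2+\nu^2}\,,
\]
so $|\Pi|\leq CN^2$. If $n$ is a unit normal to this plane, then $\Pi n=E/(n\cdot E)$, and hence $|n\cdot E|\geq cN^{-2}|E|$. Multiplying the two bounds gives the estimate for $\det F$. The one for $F^{-1}$ follows by Cramer's rule.
\end{proof}

The second step uses the plates. If the fluid were strongly compressed along the spine or the fan, the corresponding field lines would not have time to reach them.

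\begin{lemma}\label{L.lower}
Both $\sqrt R$ and $|E|$ are at least $cN^{-4/\alpha}$.
\end{lemma}

\begin{proof}
We treat the two cases together. For the fan, set $(\epsilon,\kappa,\beta):=(1,\mu,\sqrt R)$. For the spine, set $(\epsilon,\kappa,\beta):=(-1,2\mu,|E|)$. In each case the manifold in question is the unstable manifold of $\epsilon B_0$ at $p$, and $\kappa$ is the largest eigenvalue of the symmetric part of $\epsilon F^{-1}AF$.

Since the null is anchored, there are two integral curves $x(\sigma)$ of $\epsilon B_0$, defined for $\sigma\leq0$, that tend to $p$ as $\sigma\to-\infty$ and end on different plates. As $\Phi$ preserves each plate, one of them satisfies $|\Phi(x(0))-\bar p|\geq1$. We work with this curve. By \eqref{E.frozen}, $y(\sigma):=\Phi(x(\sigma))$ is an integral curve of $\epsilon B$. Put
\[
g(\sigma):=|F^{-1}(y(\sigma)-\bar p)|>0\,,
\]
so that $g(0)\geq1/\sqrt2$.

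We first estimate $g$ as $\sigma\to-\infty$. Let $\zeta(\sigma)$ be the spectral projection of $x(\sigma)-p$ onto the unstable subspace of $\epsilon A(0)$. The unstable manifold is tangent to this subspace, so $x-p=\zeta+o(|\zeta|)$. Measure $\zeta$ in the norm $|\cdot|_0$ that makes $e,v_1,v_2$ orthonormal. Since $B_0\in C^{1,\alpha}$,
\[
\frac d{d\sigma}|\zeta|_0=\kappa|\zeta|_0+O(|\zeta|_0^{1+\alpha})\,.
\]
Hence $\zeta$ decays exponentially, and $e^{-\kappa\sigma}|\zeta|_0$ has a finite limit that depends only on the curve $x$. Now $y-\bar p=L\zeta+o(|\zeta|)$, and $|F^{-1}L\zeta|=\beta|\zeta|_0$ by the definition of $F$. It follows that
\begin{equation}\label{E.asym}
\limsup_{\sigma\to-\infty}e^{-\kappa\sigma}g(\sigma)\leq C\beta\,.
\end{equation}

Next, $|B(y)-A(y-\bar p)|\leq CN|y-\bar p|^{1+\alpha}$ throughout $\RR^2\times[-1,1]$. By Lemma~\ref{L.frame},
\[
g'\leq\kappa g+C_1N^4g^{1+\alpha}\qquad\text{for all }\sigma\leq0\,.
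\]
This says precisely that the function
\[
\sigma\mapsto e^{\alpha\kappa\sigma}\big(g(\sigma)^{-\alpha}+C_1N^4/\kappa\big)
\]
is nondecreasing. Comparing its value at $\sigma=0$ with its limit at $-\infty$ and using \eqref{E.asym}, we obtain
\[
(C\beta)^{-\alpha}\leq g(0)^{-\alpha}+C_1N^4/\kappa\leq C_2N^4\,.\qedhere
\]
\end{proof}

Lemma~\ref{L.lower} contains the lower bound for $R$. For the upper bound, note that $\det L=1$, so
\[
|E|\,R\,|\det F|=|\det(E,V_1,V_2)|=|\det(e,v_1,v_2)|\,.
\]
Lemmas~\ref{L.frame} and~\ref{L.lower} then give $R\leq CN^{3+4/\alpha}$, which completes the proof of Proposition~\ref{P.rigid}.

\appendix

\section{Flows with bounded distortion}

In Section~\ref{S.torus} we used that the differential of the flow is unbounded for a dense set of fields. We deduce this from two results on transformation groups. By Pardon's theorem \cite{Par}, a locally compact group acting faithfully on a connected three-manifold is a Lie group. By Newman's theorem \cite[Section III.9]{Br}, for each closed connected Riemannian manifold there is $\eta>0$ such that every action of a compact Lie group whose orbits all have diameter less than $\eta$ is trivial.

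\begin{lemma}\label{L.distortion}
The divergence-free trigonometric polynomials whose flow satisfies $\sup_{t\geq0}\|D\varphi_t\|_{L^\infty}=\infty$ are dense among the divergence-free fields in $H^s(\TT^3)$.
\end{lemma}

\begin{proof}
For $a\in\mathbb Q^3$ and $d\geq1$, let $\mathcal A$ be the affine space of divergence-free trigonometric polynomials with mean $a$ and degree at most $d$. The union of these spaces is dense, so it suffices to prove density in each of them. Fix $T>0$ with $Ta\in2\pi\ZZ^3$, and lift the flows to $\RR^3$.

Suppose that the flow of $B\in\mathcal A$ has bounded differential for $t\geq0$. Since $\det D\varphi_t=1$, the same is true for $t\leq0$. The periodic function $\varphi_t(x)-x-ta$ has zero mean and is uniformly Lipschitz, so it is bounded uniformly in $t$. Hence all the iterates $\psi^k=\varphi_{kT}-kTa$, $k\in\ZZ$, of the map $\psi:=\varphi_T-Ta$ are uniformly bi-Lipschitz and displace points by at most a constant $C$.

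For a positive integer $\ell$, the map $x\mapsto\psi(\ell x)/\ell$ induces a homeomorphism of $\TT^3$. By the Arzel\`a--Ascoli theorem, the closure of the group it generates is compact, and its orbits have diameter at most $2C/\ell$. For large $\ell$, the two theorems above show that this group is trivial. Thus
\begin{equation}\label{E.periodic}
\varphi_T(x)=x+Ta\qquad\text{for all }x\in\RR^3\,.
\end{equation}

For each $x$, the point $\varphi_T(x)$ depends analytically on $B\in\mathcal A$. So \eqref{E.periodic} holds either on all of $\mathcal A$ or on a nowhere dense subset. If $a=0$, it fails for the field $(\sin x_2,0,0)$. If $a\neq0$, it fails for $a-(a_1\cos x_2,\,a_2\cos x_3,\,a_3\cos x_1)$, which vanishes at the origin. The lemma follows.
\end{proof}

\end{document}
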